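\documentclass[a4paper,11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
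\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fvol}{f^{\mathrm{vol}}}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scp}[2]{\langle #1,\,#2\rangle}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\sumh}{\sum\nolimits_h}
\DeclareMathOperator{\sech}{sech}

\title{Convergence of Entropy Stable Flux Differencing Schemes to Curved Shock
Fronts of the Multidimensional Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Entropy stable schemes are designed for flows with shocks. In several space
dimensions, however, their limits have been identified with a given solution of
the Euler equations only as long as that solution contains no shock.

Here, convergence to piecewise smooth solutions with a curved shock front is
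proven for the full Euler equations in two and three dimensions. The result covers
entropy conservative fluxes with Lax--Friedrichs type dissipation as well as flux
differencing schemes of arbitrarily high order with spectral viscosity, on
Cartesian grids that are not fitted to the front. No bound on the numerical
solution and no spectral condition is assumed. The $L_1$ error is of exact order
$h$ for the first class, and any order below one is reached by the second. The
shock has to be weak and to move relative to the grid, and the initial data have
to contain the numerical shock layer. The main tool is an elementary energy
estimate for the adjoint scheme, which yields stability in a discrete $H^{-1}$
norm uniformly in $h$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

The entropy conservative fluxes of Tadmor \cite{tadmor1987} and the flux
differencing form \cite{lefloch2002,fisher2013} yield entropy stable schemes of
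any order for the Euler equations. Ranocha \cite{ranocha2018} proved the accuracy
of this form for general symmetric fluxes and compared many fluxes and dissipation
operators. His article ends with the question of what entropy stability implies,
and points to the absence of convergence results for high-order schemes applied to
nonlinear systems in several space dimensions.

For smooth solutions, error estimates have been obtained recently
\cite{worku2026,ranocha2026,chen2026}. For discontinuous solutions, strong
convergence is known for scalar equations, see e.g.\ \cite{wei2026}, and for
certain systems and schemes in one dimension, see e.g.\
\cite{diperna1983,bianchini2003}. For the multidimensional Euler equations,
subsequences are known to generate measure-valued or dissipative solutions,
usually under assumed bounds on the numerical solution
\cite{fjordholm2017,feireisl2020,lukacova2023}. These limits are identified by
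weak--strong uniqueness, which does not apply to shocks. In fact, Riemann data
producing a shock admit infinitely many entropy solutions in two dimensions
\cite{chiodaroli2015,klingenberg2020}. Consistency and the entropy inequality can
therefore not suffice to identify the limit.

In this article, two classes of entropy stable schemes are proven to converge to
the curved shock fronts of Majda \cite{majda1983a,majda1983b}
(Theorem~\ref{thm:main}). One of them contains schemes of arbitrarily high order.
Existence of the numerical solution and positivity of its density and pressure are
part of the conclusion. This appears to be the first convergence theorem for a
shock capturing scheme and a curved shock of a multidimensional system. There are
three restrictions: the shock is weak, its speed does not vanish, and the discrete
initial data are prepared. For a shock that starts planar and runs into a smooth
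disturbance, the prepared data of the first class are explicit
(Corollary~\ref{cor:planar}).

The closest earlier results concern viscous regularisations. Extending the
one-dimensional theorem of Goodman and Xin \cite{goodmanxin1992}, Gu\`es,
M\'etivier, Williams and Zumbrun \cite{gmwz2005,gmwz2006} constructed viscous
solutions converging to a curved shock, also from prepared data. They use Kreiss
symmetrisers under an Evans function hypothesis, which was studied for weak shocks
by Freist\"uhler and Szmolyan \cite{freistuhler2010}. Planar limits have been
treated by relative entropy in \cite{ccvw2026}. The existence and stability theory
of discrete shock profiles \cite{majdaralston1979,liuyu1999,benzoni2002,coeuret2023}
is set in one dimension.

The proof follows the strategy of Strang \cite{strang1964} and of
\cite{goodmanxin1992,gmwz2005}: an accurate approximate solution is combined with
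a linear stability estimate. The new ingredient is this estimate
(Theorem~\ref{thm:stability}). It is a multidimensional substitute for the
antiderivative method of Goodman \cite{goodman1986} and is obtained directly on
the grid, by summation by parts.

Shock fronts are recalled in section~\ref{sec:Euler}, and the schemes and the main
result are presented in section~\ref{sec:schemes}. Discrete shock profiles and
approximate solutions are constructed in sections~\ref{sec:profiles} and
\ref{sec:approximate}. Linear stability is the subject of
section~\ref{sec:stability}, and the proof is completed in
section~\ref{sec:convergence}. Section~\ref{sec:summary} contains conclusions and
open problems.

\section{Euler Equations and Shock Fronts}
\label{sec:Euler}

Let $d\in\{2,3\}$ and $\T^d=\R^d/\Z^d$. The Euler equations of a perfect gas with
$\gamma>1$ read
\begin{equation}\label{eq:Euler}
  \partial_t u+\sum_{j=1}^d\partial_jf_j(u)=0,\qquad
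  u=\begin{pmatrix}\rho\\ \rho v\\ E\end{pmatrix},\qquad
  f_j(u)=\begin{pmatrix}\rho v_j\\ \rho v_jv+pe_j\\ (E+p)v_j\end{pmatrix},
\end{equation}
where $p=(\gamma-1)(E-\rho|v|^2/2)$. On $\cU=\{\rho>0,\ p>0\}$, the entropy
$\eta=-\rho\log(p\rho^{-\gamma})/(\gamma-1)$ has a positive definite Hessian. Set
\[
  w=\eta'(u),\qquad S=\eta''(u)^{-1},\qquad A_j=f_j'(u),\qquad
  f_\xi=\sum_j\xi_jf_j,\qquad A_\xi=\sum_j\xi_jA_j .
\]
The matrices $A_jS$ are symmetric. For a unit vector $\nu$, the smallest
eigenvalue of $A_\nu$ is $\lambda=v\cdot\nu-c_s$, with $c_s^2=\gamma p/\rho$. It
is simple and genuinely nonlinear. If $A_\nu r=\lambda r$,
$A_\nu^T\ell=\lambda\ell$ and $\ell\cdot r=1$, then
\begin{equation}\label{eq:Sl}
  S\ell=(\ell\cdot S\ell)\,r .
\end{equation}

\begin{lemma}\label{lem:coupling}
If $\tau\ne0$ is orthogonal to $\nu$, then $A_\tau^T\ell$ and $\ell$ are linearly
independent.
\end{lemma}
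\begin{proof}
In primitive variables, $A_\tau-v\cdot\tau$ maps $(\dot\rho,\dot v,\dot p)$ to
$(\rho\,\tau\cdot\dot v,\ \tau\dot p/\rho,\ \rho c_s^2\,\tau\cdot\dot v)$, and
$\ell$ is a multiple of the linear form $\dot p-\rho c_s\,\nu\cdot\dot v$. The
composition is $\rho c_s^2\,\tau\cdot\dot v$, which is not a multiple of that form.
\end{proof}

\subsection{Shock Fronts}

Let $\Sigma$ be the surface in space-time swept out by a smooth family of compact
embedded hypersurfaces $\Sigma_t\subset\T^d$ with unit normal $\nu$ and normal
speed $s$. A function is \emph{piecewise smooth} if it is $C^\infty$ off $\Sigma$
and up to $\Sigma$ from either side. Its traces carry the indices $\pm$, where
$\nu$ points from $-$ to $+$, and $\jump u=u_+-u_-$.

\begin{definition}
A \emph{shock front solution} is a piecewise smooth weak solution of
\eqref{eq:Euler}, defined for $t$ in a neighbourhood of $[0,T]$, with
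$v_-\cdot\nu>s$ and $p_+>p_-$ on $\Sigma\neq\emptyset$.
\end{definition}

Such solutions exist locally in time for compatible data \cite{majda1983b}. Let
$\psi$ be the signed distance to $\Sigma_t$ and $\pi$ the projection onto
$\Sigma_t$, both defined on a small tubular neighbourhood $\cT$ of $\Sigma$.
Functions on $\Sigma$ are extended to $\cT$ by composition with $\pi$. Then
\[
  \nabla_{t,x}\psi=\mathbf n:=(-s,\nu)\qquad\text{in }\cT .
\]
Fix a cutoff $\chi=\chi(\psi)\in[0,1]$, supported in $\cT$ and equal to one near
$\Sigma$, and a smooth step function $\sigma\colon\R\to[0,1]$ with $\sigma(z)=0$
for $z\le-1$ and $\sigma(z)=1$ for $z\ge1$. The Dirac measure composed with $\psi$
is denoted by $\delta_\Sigma$.

\subsection{The Linearised Problem}

Perturbing the state by $q$ and displacing the front by $\phi\nu$ leads to the
linear operator
\begin{equation}\label{eq:Majda}
  \cL(q,\phi)=\partial_t\bigl(q-\phi\jump u\delta_\Sigma\bigr)
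  +\sum_j\partial_j\bigl(A_j(u)q-\phi\jump{f_j}\delta_\Sigma\bigr).
\end{equation}
By the Rankine--Hugoniot condition, no derivative of $\delta_\Sigma$ occurs. Thus,
$\cL(q,\phi)=g+g_\Sigma\delta_\Sigma$ means
\[
  \partial_tq+\sum_j\partial_j(A_jq)=g\ \text{ off }\Sigma,\qquad
  \jump{(A_\nu-s)q}-\partial_t(\phi\jump u)-\sum_j\partial_j(\phi\jump{f_j})
  =g_\Sigma\ \text{ on }\Sigma .
\]
The following classical result is used without proof.

\begin{theorem}[Majda]\label{thm:Majda}
Let $u$ be a shock front solution. For piecewise smooth $g$ and smooth $g_\Sigma$
on $0\le t\le T$, the equation $\cL(q,\phi)=g+g_\Sigma\delta_\Sigma$ has a solution
with $q$ piecewise smooth and $\phi$ smooth. Its piecewise $C^n$ norm is bounded
by a constant times the $C^{n+n_0}$ norm of the data for all $n$, where
$n_0=n_0(d)$. If the data vanish near $\{0\}\times\Sigma_0$, there is also a
solution that vanishes near this set and satisfies $q(0)=0$.
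\end{theorem}

\begin{remark}
Existence and estimates in all Sobolev spaces, for uniformly stable fronts and data
vanishing in the past, are proven in \cite{majda1983a}, \cite{metivier2001} and
\cite[Chapter 12]{benzoniserre2007}. Shocks in a perfect gas are uniformly stable
\cite{majda1983a}, \cite[Chapter 15]{benzoniserre2007}. Compact fronts are reduced
to graphs by a partition of unity, the commutators being of lower order. The
formulation above follows by extending the data to $t<0$ and cutting them off
there. For the last statement, the Cauchy problem with $q(0)=0$ is first solved for
a short time, during which the solution stays away from $\Sigma$. After
subtracting this solution, cut off in time, the data vanish for small $t$.
\end{remark}

\section{Flux Differencing Schemes and Main Result}
\label{sec:schemes}

\subsection{Summation-by-Parts Operators}

Consider the grid $h\Z^d/\Z^d$, where $1/h$ is an integer. Write $\sumh$ for $h^d$
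times the sum over the grid, $\scp ab=\sumh a\cdot b$, and $\norm a^2=\scp aa$. Let
$D_j^\pm$ be the forward and backward difference quotients and
$\Delta_h=\sum_jD_j^-D_j^+$. The discrete $H^1$ norm is given by
$\norm a_1^2=\norm a^2+\sum_j\norm{D_j^+a}^2$, and $\norm\cdot_{-1}$ is its dual
norm. Then
\begin{equation}\label{eq:inverse}
  \norm{D_j^-a}_{-1}\le\norm a,\qquad \norm a\le Ch^{-1}\norm a_{-1},\qquad
  \norm a_\infty\le h^{-d/2}\norm a .
\end{equation}
The derivative operators are the periodic summation-by-parts operators
\[
  D_ja(x)=\frac1h\sum_{|n|\le M}\alpha_n\,a(x+nhe_j),\qquad
  \alpha_{-n}=-\alpha_n,\qquad\sum_nn\alpha_n=1 .
\]
They include the central differences of order $2M$. Finally, $P_m$ is the
orthogonal projection of grid functions onto the modes $e^{2\pi i\xi\cdot x}$ with
$\xi\in\Z^d$, $|\xi|_\infty\le m$.

\subsection{Entropy Stable Schemes}

Let $\fvol_j$ be smooth, symmetric, consistent and entropy conservative two-point
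fluxes, e.g.\ those of Ismail and Roe or of Chandrashekar, see \cite{ranocha2018}.
The schemes are
\begin{equation}\label{eq:scheme}
  \partial_tu(x)+\sum_{j,n}\frac{2\alpha_n}h\fvol_j\bigl(u(x),u(x+nhe_j)\bigr)
  =h\sum_jD_j^-\bigl(H_jD_j^+w\bigr)-hH_0\Delta_hP_mw .
\end{equation}
Here, $w=w(u)$, and $H_j=H_j(u(x),u(x+he_j))$, $1\le j\le d$, are smooth symmetric
positive definite matrices. Two classes are considered.
\begin{itemize}
\item[(LF)] $H_0=0$, and $m=1$ by convention. If $H_j$ is $\lambda_j/2$ times the
mean of $S$ along the segment joining the two entropy variables, the dissipative
flux is $-\lambda_j/2$ times the jump of $u$. For $M=1$, these are the entropy
conservative fluxes with local Lax--Friedrichs dissipation of
\cite[Section 6.1]{ranocha2018}, with any smooth positive wave speed estimate
$\lambda_j$.
\item[(SV)] $H_1=\dots=H_d=H_0$ is constant. This is the spectral viscosity of
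Tadmor \cite{tadmor1989}, applied to the entropy variables. If $m$ grows like a
positive power of $1/h$, the right-hand side $hH_0\Delta_h(I-P_m)w$ is
$O(h^\infty)$ for smooth functions. By \cite[Theorem 3.1]{ranocha2018}, the
truncation error then has the order of $D_j$, which is arbitrary.
\end{itemize}
Both classes are conservative. They are entropy stable, since
\[
  \frac{d}{dt}\sumh\eta(u)=-h\sum_j\scp{D_j^+w}{(H_j-H_0P_m)D_j^+w}\le0 .
\]
Neither uses a limiter or any information on the position of the shock.

With $u_n=u(x+nhe_j)$ and the numerical flux
\[
  F_j=2\sum_{n=1}^M\alpha_n\sum_{l=0}^{n-1}\fvol_j(u_{-l},u_{n-l})
  -H_j(u_0,u_1)\bigl(w(u_1)-w(u_0)\bigr),
\]
which is smooth and consistent with $f_j$, the scheme becomes
\begin{equation}\label{eq:scheme2}
  \partial_tu+\cF(u)=0,\qquad\cF(u)=\sum_jD_j^-F_j(u)+hH_0\Delta_hP_mw(u).
\end{equation}
On the diagonal, both partial derivatives of $\fvol_j$ equal $A_j/2$
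\cite[Lemma 3.1]{ranocha2018}. Hence, the linearisation of $D_j^-F_j$ at a constant
state is
\begin{equation}\label{eq:frozen}
  A_jD_j-hH_jS^{-1}D_j^-D_j^+ .
\end{equation}

\subsection{Main Result}

In the following statement, $U$ is the discrete shock profile of
Theorem~\ref{thm:profile}, and the sign in $u_\pm$ is that of $\psi$. Points on
$\Sigma$ are assigned to the side $+$.

\begin{theorem}\label{thm:main}
There are $K,\kappa>0$, depending only on $d$ and satisfying $K\kappa\le1/4$, with
the following property. For each scheme of class {\upshape(LF)} or {\upshape(SV)},
each compact set $\cK\subset\cU$ and each $s_0>0$, there is $\epsilon_0>0$ as
follows. Let $u$ be a shock front solution with values in $\cK$ and
\begin{equation}\label{eq:hypothesis}
  |u_+-u_-|\le\epsilon_0,\qquad|s|\ge s_0\qquad\text{on }\Sigma,
\end{equation}
and let $1\le m\le h^{-\kappa}$. Then there are grid functions $u_h^0$ such that,
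for every family of initial data with
\begin{equation}\label{eq:data}
  \norm{u_h(0)-u_h^0}_{-1}=o(h^{1+d/2}),
\end{equation}
the following holds for all sufficiently small $h$.
\begin{enumerate}
\item[(i)] The solution $u_h$ of \eqref{eq:scheme} exists on $[0,T]$ and stays in a
compact subset of $\cU$ that is independent of $h$.
\item[(ii)] With constants $c_*,C_*>0$ independent of $h$ and $m$,
\[
  c_*h\le\sumh|u_h(t)-u(t)|\le C_*m^Kh,\qquad0\le t\le T .
\]
\item[(iii)] There is a smooth function $\phi$ on $\Sigma$, with
$|\phi|\le C_*m^K$ and depending on $h$ only through $m$, such that
\[
  \max_{0\le t\le T}\bigl\|u_h-u-\chi\,\bigl(U(\pi,\psi/h-\phi)-u_\pm\bigr)
  \bigr\|_\infty\to0\qquad(h\to0).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The threshold $\epsilon_0$ does not depend on $T$, on the shape of the front, or on
the derivatives of $u$. The front may be closed and take every direction relative
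to the grid, and the flow on both sides need not be close to a constant. In class
(LF), the error is of exact order $h$. In class (SV) with
$m=\lfloor h^{-\kappa'}\rfloor$, $0<\kappa'\le\kappa$, it is $O(h^{1-K\kappa'})$,
while the formal order is that of $D_j$. No attempt is made to optimise $K$ and
$\kappa$.
\end{remark}

In general, $u_h^0$ consists of the exact data, the profile, and corrections of size
$O(m^Kh)$ that solve linear problems. In the setting of a shock running into a
vortex or an entropy wave, no corrections are needed.

\begin{corollary}\label{cor:planar}
Consider class {\upshape(LF)}. If, near $\{0\}\times\Sigma_0$, the front is planar
and $u$ is constant on each side, then Theorem~\ref{thm:main} holds with
$u_h^0=u(0)+\chi\,(U(\psi/h)-u_\pm)$.
\end{corollary}

\begin{corollary}\label{cor:RK}
Theorem~\ref{thm:main} remains true at the discrete time levels if
\eqref{eq:scheme} is integrated by an explicit Runge--Kutta method of order $N$
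with $\Delta t=o\bigl(h^{1+(d+4)/(2N)}\bigr)$.
\end{corollary}

From now on, $u$ is a fixed solution satisfying \eqref{eq:hypothesis}. Constants
$c,C>0$ depend only on the scheme, $\cK$ and $s_0$. Constants $c_*,C_*$ and the
meaning of ``$h$ small'' may also depend on $u$. None of them depends on $h$ or
$m$. The exponent $K$ is increased finitely many times, and $\kappa=1/(4K)$ is
fixed at the end.

\section{Discrete Shock Profiles}
\label{sec:profiles}

For a function $U(z)$, let $F_j[U](z)$ be the flux $F_j$ evaluated at
$u_n=U(z+n\nu_j)$, and set
\begin{equation}\label{eq:G}
  \cG(U)(z)=-sU(z)+\sum_j\nu_j\int_0^1F_j[U](z-z'\nu_j)\,dz' .
\end{equation}
Then $\partial_z\cG(U)=-sU'+\sum_j\bigl(F_j[U](z)-F_j[U](z-\nu_j)\bigr)$. Thus,
$U((x\cdot\nu-st)/h)$ solves $\partial_tu+\sum_jD_j^-F_j(u)=0$ if and only if
$\cG(U)$ is constant. Profiles of one-dimensional semidiscrete schemes were
constructed in \cite{benzoni2002}. Here, the shifts $\nu_j$ vary and are in general
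incommensurable, so a rescaling in Fourier space in the spirit of Friesecke and
Pego \cite{friesecke1999} is used instead.

At a point $y\in\Sigma$, let $\lambda,r,\ell$ belong to $(u_-,\nu)$, and set
$b=\sum_j\nu_j^2\,\ell\cdot H_j(u_-,u_-)S^{-1}r$. By \eqref{eq:Sl}, $b\ge c$.
Normalise $r$ and define the strength $\epsilon=\epsilon(y)$ by
\begin{equation}\label{eq:normalisation}
  \nabla_u\lambda\cdot r=\ell\cdot f_\nu''(u_-)(r,r)=2b,\qquad\lambda-s=2b\epsilon .
\end{equation}
The expansion of the shock curve gives $u_+-u_-=-2\epsilon r+O(\epsilon^2)$ and
$c_*\le\epsilon\le C\epsilon_0$. Write $\jap z=(1+z^2)^{1/2}$, and let $\cS$ be the
Schwartz space.

\begin{theorem}\label{thm:profile}
If $\epsilon_0$ is small, there is a smooth function $U(y,z)$ on $\Sigma\times\R$
with $\partial_z\cG(U)=0$, $U(y,\pm\infty)=u_\pm$ and
$U'=\partial_zU\in C^\infty(\Sigma;\cS)$. It satisfies
\begin{equation}\label{eq:profile}
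  |U-u_-+\epsilon(1+\tanh\epsilon z)r|\le C\epsilon^2,\qquad
  |U'+\epsilon^2\sech^2(\epsilon z)\,r|+|U''|\le C\epsilon^3\jap{\epsilon z}^{-2}.
\end{equation}
For $g\in C^\infty(\Sigma;\cS)$, the equation $\cG'(U)V=g$ has a solution
$V\in C^\infty(\Sigma;\cS)$. Each seminorm of $V$ is bounded by $C_*$ times a
seminorm of $g$, whose order depends only on the order of the former.
\end{theorem}

By \eqref{eq:frozen}, the derivative of $\cG$ at a constant state $\bar u$ is a
Fourier multiplier. Its symbol $G(\bar u,k)$ is determined by
\begin{equation}\label{eq:symbol}
  ik\,G(\bar u,k)\,S=i\Bigl(-skS+\sum_j\beta(k\nu_j)A_jS\Bigr)
  +2\sum_j(1-\cos k\nu_j)H_j,
\end{equation}
where $\beta(\xi)=\sum_n\alpha_n\sin n\xi$. The symbol and all its derivatives with
respect to $k$ are bounded.

\begin{lemma}\label{lem:symbol}
For each $k_0>0$, the matrix $G(\bar u,k)^{-1}$ and all its derivatives with respect
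to $k$ are bounded on $|k|\ge k_0$, uniformly for $\bar u\in\cK$, $|\nu|=1$ and
$s_0\le|s|\le C$.
\end{lemma}
\begin{proof}
Let $Z$ be the matrix \eqref{eq:symbol} and $\delta=\sum_j(1-\cos k\nu_j)$. The
Hermitian part of $Z$ is the last sum, so $|Za|\ge c\delta|a|$. Since
$|\beta(k\nu_j)|+\delta\le C\sqrt\delta$, also
$|Za|\ge(cs_0|k|-C\sqrt\delta)|a|$. If $C\sqrt\delta\le cs_0|k|/2$, the second
bound gives $|Za|\ge c|k||a|$. Otherwise $\delta\ge ck^2\ge ck_0|k|$, and the first
bound applies. Hence $G^{-1}$ is bounded, and so are its derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
\emph{Step 1: the rescaled symbol.} The matrix
\[
  G(u_-,k)-2b\epsilon=A_\nu-\lambda-ik\sum_j\nu_j^2H_jS^{-1}+O(k^2)
\]
does not depend on $\epsilon$. For $|k|\le k_0$ with $k_0$ small, it has a simple
eigenvalue $-ibk+O(k^2)$ with smooth projector $\Pi(k)$, $\Pi(0)=r\ell^T$, and its
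other eigenvalues stay away from zero. Therefore, $G^{-1}$ is the sum of
$\Pi(k)/(2b\epsilon-ibk+O(k^2))$ and a uniformly smooth function. It follows that the
$n$-th derivative of $G^{-1}-\Pi(0)/(2b\epsilon-ibk)$ is $O((\epsilon+|k|)^{-n})$ for
$|k|\le k_0$. For $|k|\ge k_0$, it is bounded by Lemma~\ref{lem:symbol}. Thus,
\begin{equation}\label{eq:M}
  \cM_\epsilon(\xi)=\epsilon\,G(u_-,\epsilon\xi)^{-1},\quad
  \cM_0(\xi)=\frac{r\ell^T}{b(2-i\xi)}\quad\text{satisfy}\quad
  |\partial_\xi^n(\cM_\epsilon-\cM_0)|\le C\epsilon,\ \ n\le3 .
\end{equation}

\emph{Step 2: existence.} Let $\cH^n$ be the space of all $V(X)$ with
$\jap X^2V\in H^n(\R)$, and let $\tilde\cH^n=\cH^n\oplus(1+\tanh X)\R^{d+2}$. A
multiplier $\cM$ acts on both spaces with norm at most
$C\norm{\cM}_{W^{3,\infty}}$. Here, $\cM(1+\tanh)$ is the sum of $\cM(0)(1+\tanh)$
and the multiplier $(\cM(\xi)-\cM(0))/(i\xi)$ applied to $\sech^2$. Moreover, $\cM_0$
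maps $\tilde\cH^2$ into $\tilde\cH^3$.

For $U(z)=u_-+\epsilon W(\epsilon z)$, Taylor's formula gives
\[
  \cG(U)-\cG(u_-)=\epsilon^2\bigl(\cM_\epsilon^{-1}W+\cN_\epsilon(W)\bigr),
\]
where $\cN_\epsilon(W)$ is an average of smooth functions of $\epsilon$ and of
translates of $W$ by $O(\epsilon)$. By consistency,
$\cN_0(W)=\frac12f_\nu''(u_-)(W,W)$. On bounded subsets of $\tilde\cH^3$, the map
$\cN_\epsilon$ is bounded in $C^1$ with values in $\tilde\cH^3$, and
$\cN_\epsilon-\cN_0=O(\epsilon)$ in $C^1$ with values in $\tilde\cH^2$. For
$V\in\cH^3$, set
\[
  \Phi_\epsilon(V)=W+\cM_\epsilon\cN_\epsilon(W),\qquad
  W=\frac{u_+-u_-}{2\epsilon}(1+\tanh X)+V,
\]
where the fraction means $-r$ for $\epsilon=0$. By the Rankine--Hugoniot condition,
$\Phi_\epsilon(V)\in\cH^3$. Writing
$\cM_\epsilon\cN_\epsilon-\cM_0\cN_0
=(\cM_\epsilon-\cM_0)\cN_\epsilon+\cM_0(\cN_\epsilon-\cN_0)$ shows that
$\Phi_\epsilon-\Phi_0=O(\epsilon)$ in $C^1$ on the unit ball of $\cH^3$.

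The function $W_1=-(1+\tanh X)$ solves $W_1'=2W_1+W_1^2$. By
\eqref{eq:normalisation}, this says that $\Phi_0(0)=0$. Split $V=V_1r+V_2$ with
$\ell\cdot V_2=0$. Then $\Phi_0'(0)$ is triangular. Its diagonal entries are the
identity on $V_2$ and
\[
  V_1\mapsto-(2-\partial_X)^{-1}\bigl(V_1'+2V_1\tanh X\bigr).
\]
The problem $V_1'+2V_1\tanh X=g$, $V_1(0)=0$, has the unique solution
$V_1=\sech^2X\int_0^Xg\cosh^2$. The kernel of this integral operator is bounded by
$4e^{-2|X-X'|}$, so it maps $\cH^2$ into $\cH^3$. Thus, $\Phi_0'(0)$ is an
isomorphism from $\cH^3_0=\{V\in\cH^3:\ell\cdot V(0)=0\}$ onto $\cH^3$, with inverse
bounded by $C$.

By the contraction principle, $\Phi_\epsilon$ has a unique zero $V$ in a ball of
fixed radius in $\cH_0^3$, and $\norm V_{\cH^3}\le C\epsilon$. This yields $U$ and
\eqref{eq:profile}. Furthermore, $\Phi_\epsilon'(V)$ is an isomorphism, and hence so
is $\cG'(U)\colon\cH_0^3\to\cH^3$.

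\emph{Step 3: regularity and decay.} The integrals in \eqref{eq:G} gain one
derivative and $s\neq0$, so all derivatives of $U$ are bounded. Suppose that
$V\in L^2$ and $\cG'(U)V=g\in\cS$. Then
\[
  \cG'(u_+)(\sigma V)=\sigma g+[\cG'(u_+),\sigma]V-\sigma\bigl(\cG'(U)-\cG'(u_+)\bigr)V .
\]
The commutator has compact support, and the coefficients of the last term are
$O(\jap z^{-2})$. By Lemma~\ref{lem:symbol} and the invertibility of
$G(u_+,0)=A_\nu(u_+)-s$, the symbol $G(u_+,k)^{-1}$ and its derivatives are bounded
on $\R$. It thus preserves all polynomially weighted $L^2$ spaces. The same applies
to $(1-\sigma)V$ and $u_-$. Each use of these identities gains two powers of decay,
and each use of \eqref{eq:G} gains one derivative. Hence $V\in\cS$, with bounds that
are uniform in $y$. In particular, $U'\in\cS$, because $\cG'(U)U'=0$. Moreover,
$\cI_yV=(\cG'(U)V,\ \ell\cdot V(0))$ defines an isomorphism $\cS\to\cS\times\R$ whose
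inverse is bounded uniformly in $y$.

\emph{Step 4: dependence on $y$.} The functions
$V_y=U-u_--\frac12\jump u(1+\tanh\epsilon z)$ form a bounded, hence precompact,
subset of $\cS$. By uniqueness, $y\mapsto V_y$ is continuous in $\cS$. Subtracting
the profile equations at $y$ and $y'$ expresses $\cI_y(V_{y'}-V_y)$ as the sum of a
term $O(|y'-y|)$, caused by the explicit dependence on $y$, and a quadratic
remainder in $V_{y'}-V_y$. This gives Lipschitz continuity in $\cH^3$. The remainder
is then $o(|y'-y|)$ in $\cS$. Thus, $V_y$ is differentiable, and its derivative is
$\cI_y^{-1}$ applied to a function that is as regular in $y$ as $V_y$. Using
$\cI_{y'}^{-1}-\cI_y^{-1}=\cI_{y'}^{-1}(\cI_y-\cI_{y'})\cI_y^{-1}$, induction shows
that $V_y$ and $V=\cI_y^{-1}(g,0)$ are smooth in $y$, with the stated bounds.
\end{proof}

\section{Approximate Solutions}
\label{sec:approximate}

In this section, $x$ ranges over the whole torus, and $m$ is a parameter independent
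of $h$. Let $\bar P_m$ be the truncation of Fourier series on $\T^d$ to
$|\xi|_\infty\le m$. The residual of a function $a$ is
\[
  R(a)=\partial_ta+\sum_jD_j^-F_j(a)+hH_0\Delta_h\bar P_mw(a).
\]

\subsection{Layer Functions}

\begin{definition}
A \emph{layer function} is a family $a=a_h(t,x)$ with two properties. Off $\Sigma$,
it is smooth in $(h,t,x)$ up to $h=0$. In a fixed neighbourhood of $\Sigma$, it equals
$\mathbf a(h,t,x,\psi/h)$, where $\mathbf a(h,t,x,z)$ is smooth up to $h=0$ and
$\partial_z\mathbf a$ decreases rapidly in $z$, together with all its derivatives.
Its \emph{outer part} is the piecewise smooth function $a^\out=a|_{h=0}$, and its
\emph{inner part} is $a^\inn(y,z)=\mathbf a(0,y,z)$, $y\in\Sigma$.

A function depending also on $m$ is \emph{moderate} if each of the corresponding
seminorms is bounded by $C_*m^{K'}$. For a layer function, this is required on a
range $0\le h\le c_*m^{-K}$. The exponent $K'$ may depend on the seminorm, but not on
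$u$ or on the scheme.
\end{definition}

Layer functions are preserved by products, by composition with smooth functions, by
$h\partial_t$ and $h\partial_j$, and by the shifts $x\mapsto x+nhe_j$. For the
shifts, note that $(\psi(x+nhe_j)-\psi(x))/h$ is smooth and equals $n\nu_j$ at $h=0$.

\begin{lemma}\label{lem:layer}
Let $a$ be a layer function.
\begin{enumerate}
\item[(a)] If $a^\out=0$, then $a/h$ is bounded in $L^1$ and converges in
distributions to $g+(\int a^\inn dz)\,\delta_\Sigma$, where $g$ is the piecewise
smooth limit of $a/h$ off $\Sigma$.
\item[(b)] If $a^\out=0$ and $a^\inn=0$, then $a/h$ is a layer function.
\item[(c)] $\bar P_ma$ is smooth in $(h,t,x)$ and equals $\bar P_ma^\out$ at $h=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mathbf a|_{h=0}=(1-\sigma(z))a^-(t,x)+\sigma(z)a^+(t,x)+a^0(t,x,z)$, with
$a^0$ rapidly decreasing. If $a^\out=0$, then $a^+=0$ for $\psi\ge0$. The value of the
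second term at $z=\psi/h$ is thus unchanged by the factor $1-\sigma(z-1)$, which
makes it compactly supported in $z$. The first term is treated likewise. Hence, near
$\Sigma$, the function $a$ equals $a^1(t,x,\psi/h)$ plus $h$ times a layer function,
where $a^1$ decreases rapidly and $a^1|_\Sigma=a^\inn$. This gives (a). If
$a^\inn=0$, then $a^1=\psi a^2=hza^2$ with smooth $a^2$, which gives (b). For (c),
subtract the limits of $\mathbf a$ as $z\to\pm\infty$ on the two sides of $\Sigma$,
and substitute $\psi=hz$ in the remaining part of each Fourier coefficient.
\end{proof}

Consequently, if $a$ has values in a compact subset of $\cU$, then $hR(a)$ is a layer
function with
\begin{equation}\label{eq:hR}
  (hR(a))^\out=0,\qquad(hR(a))^\inn=\partial_z\cG(a^\inn).
\end{equation}

\subsection{Matched Expansions}

For piecewise smooth $q$, let $q^\pm$ be smooth extensions of its two pieces across
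$\Sigma$, obtained by a continuous extension operator. Set
$q^\sigma=(1-\sigma(\psi/h))q^-+\sigma(\psi/h)q^+$ in $\cT$ and $q^\sigma=q$
elsewhere. For a function $\phi$ on $\Sigma$, define
\begin{equation}\label{eq:leading}
  \bar u_\phi=u^\sigma+\chi\,\Bigl(U(\pi,\psi/h-\phi)
  -(1-\sigma(\psi/h))u_--\sigma(\psi/h)u_+\Bigr).
\end{equation}
This layer function has outer part $u$ and inner part $U(y,z-\phi)$.

\begin{theorem}\label{thm:approximate}
There are a moderate function $\phi\in C^\infty(\Sigma)$ and a function $\tilde u$ such
that $(\tilde u-\bar u_\phi)/h$ and $R(\tilde u)/h^3$ are moderate layer functions.
\end{theorem}

\begin{proof}
Functions $u_k$ are constructed such that
\begin{equation}\label{eq:induction}
  R(u_k)=h^{k-1}a_k\quad\text{with a layer function $a_k$ and }a_k^\out=0 .
\end{equation}
Let $u_1=\bar u_0$. By \eqref{eq:hR}, the profile equation and
Lemma~\ref{lem:layer}(b), $R(u_1)$ is a layer function. Its outer part vanishes since
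$u$ solves \eqref{eq:Euler}. Now assume \eqref{eq:induction} for some $k\geq1$.

\emph{Step 1: removing the mass of the residual.} By Lemma~\ref{lem:layer}(a),
$h^{-k}R(u_k)$ converges to some $g+g_\Sigma\delta_\Sigma$. Use
Theorem~\ref{thm:Majda} to solve $\cL(q,\phi_k)=-g-g_\Sigma\delta_\Sigma$. Put
$\phi=\phi_1$ and
\[
  \hat u_1=\bar u_\phi+hq^\sigma,\qquad
  \hat u_k=u_k-h^{k-1}\chi\phi_kU'(\pi,\psi/h-\phi)+h^kq^\sigma\quad(k\ge2).
\]
In both cases, $h^{1-k}(\hat u_k-u_k)$ and $h^{1-k}(F_j(\hat u_k)-F_j(u_k))$ are layer
functions. Off $\Sigma$, they equal $hq+O(h^2)$ and $hA_jq+O(h^2)$. For $k=1$, their
inner parts are differences of two translates of $U$ and of $F_j[U]$. For $k\ge2$,
they are $-\phi_k$ times translates of $U'$ and of $\partial_zF_j[U]$. Their integrals
are therefore $-\phi_k\jump u$ and $-\phi_k\jump{f_j}$. By Lemma~\ref{lem:layer}(c),
the term of $R$ containing $\bar P_m$ changes only by $O(h^{k+1})$. Comparing with
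\eqref{eq:Majda}, Lemma~\ref{lem:layer}(a) yields
$h^{-k}(R(\hat u_k)-R(u_k))\to\cL(q,\phi_k)$, that is,
\begin{equation}\label{eq:zero-mass}
  h^{-k}R(\hat u_k)\to0\quad\text{in distributions}.
\end{equation}

Moreover, $R(\hat u_k)=h^{k-1}\hat a$ with a layer function $\hat a$ and
$\hat a^\out=0$. For $k=1$, this is seen as for $u_1$. For $k\ge2$, the layer function
$h^{2-k}(R(\hat u_k)-R(u_k))$ is $O(h^2)$ off $\Sigma$, and its inner part is a
translate of $-\phi_k\partial_z(\cG'(U)U')=0$, so Lemma~\ref{lem:layer}(b) applies.
Now \eqref{eq:zero-mass} shows that $\int\hat a^\inn dz=0$ and that $\hat a=O(h^2)$
off $\Sigma$.

\emph{Step 2: correcting the layer.} The antiderivative of $\hat a^\inn$ belongs to
$C^\infty(\Sigma;\cS)$. By Theorem~\ref{thm:profile}, there is
$V\in C^\infty(\Sigma;\cS)$ with
\[
  \cG'\bigl(U(\cdot-\phi)\bigr)V=-\int_{-\infty}^z\hat a^\inn\,dz' .
\]
Set $u_{k+1}=\hat u_k+h^k\chi V(\pi,\psi/h)$. The layer function
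$h^{1-k}(R(u_{k+1})-R(\hat u_k))$ has inner part $-\hat a^\inn$ and is $O(h^2)$ off
$\Sigma$. Hence, $h^{1-k}R(u_{k+1})$ has inner part zero and is $O(h^2)$ off
$\Sigma$. Lemma~\ref{lem:layer}(b) gives \eqref{eq:induction} for $k+1$. Take
$\tilde u=u_4$.

\emph{Step 3: dependence on $m$.} Finitely many operations have been performed, and
each preserves moderateness. The linear ones, including the solution operators of
Theorems~\ref{thm:Majda} and \ref{thm:profile}, bound each seminorm by a fixed higher
one, with an extra power of $m$ in the case of $\bar P_m$. Products and translations
by $\phi$ in $z$ obey polynomial bounds. So do compositions, since for
$h\le c_*m^{-K}$ their arguments stay in a fixed compact subset of $\cU$.
\end{proof}

\subsection{Aliasing}

The scheme contains $P_m$ instead of $\bar P_m$, and the layer is not resolved by the
grid. The resulting error becomes small after integration in time, because the shock
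moves.

\begin{lemma}\label{lem:aliasing}
If $a$ is a moderate layer function, the coefficients of the trigonometric polynomial
$\int_0^t(P_m-\bar P_m)a\,dt'$ are bounded by $C_*m^Kh^2$.
\end{lemma}
\begin{proof}
The vector field $Z_j=\partial_j+(\chi\nu_j/s)\partial_t$ annihilates $\psi$ near
$\Sigma$, so $Z_ja$ is a moderate layer function. Moreover,
\[
  \partial_j\int_0^ta\,dt'
  =\int_0^t\bigl(Z_ja+a\,\partial_t(\chi\nu_j/s)\bigr)dt'
  -\Bigl[\frac{\chi\nu_j}s\,a\Bigr]_0^t .
\]
The spatial derivatives of order at most $d$ of a moderate layer function have $L^1$
norms at most $C_*m^Kh^{1-d}$. For $|\xi|_\infty\le m$, the same bound therefore holds
for the derivatives of order $d+1$ of $\Phi=e^{-2\pi i\xi\cdot x}\int_0^ta\,dt'$. The
coefficient in question is
\[
  \sumh\Phi-\int_{\T^d}\Phi=\sum_{0\ne n\in\Z^d}\hat\Phi(n/h),
\]
and its modulus is at most $Ch^{d+1}\norm{\nabla^{d+1}\Phi}_{L^1}\le C_*m^Kh^2$.
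\end{proof}

\section{Linear Stability}
\label{sec:stability}

From now on, $m\le h^{-\kappa}$. Let $L=L(t)$ be the linearisation of
$\sum_jD_j^-F_j$ at the grid values of $\tilde u(t)$.

\begin{theorem}\label{thm:stability}
If $\epsilon_0$ is small, then for small $h$ all solutions of
$\partial_t\omega+L\omega=g_0$ satisfy
\[
  \norm{\omega(t)}_{-1}+\Bigl(h\int_0^t\norm\omega^2\Bigr)^{1/2}
  \le C_*\Bigl(\norm{\omega(0)}_{-1}+\int_0^t\norm{g_0}_{-1}\Bigr),\qquad0\le t\le T .
\]
\end{theorem}

As in the scalar theory of Tadmor \cite{tadmor1991}, the gradient $Y$ of the solution
of the adjoint problem is estimated. Terms of size $1/h$ arise in the layer, and three
mechanisms control them. Compression controls the normal derivative of the component
along $\ell$. A weight, as in \cite{goodman1986}, controls the other components. For
the tangential derivatives of the component along $\ell$, compression has the wrong
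sign. They are controlled through Lemma~\ref{lem:coupling}, by a skew-symmetric
compensator in the spirit of Shizuta and Kawashima \cite{shizuta1985}. The compensator
is built from a null Lagrangian, so it produces no first-order terms outside the layer.

\subsection{Structure of the Layer}

In $\cT$, set
\[
  X=\epsilon\Bigl(\frac\psi h-\phi\Bigr),\qquad
  \theta=\frac\epsilon h\jap X^{-2},\qquad
  \theta_0=\frac\epsilon h\sech^2X,\qquad
  \Theta=\chi\arctan X,
\]
and extend the last three functions by zero. Note that $h\theta\le\epsilon$ and
$\theta_0\le\theta$. In this section, $\nabla$ is the gradient in $(t,x)$.

\begin{lemma}\label{lem:background}
For small $h$,
\begin{align}
  \theta\,|\tilde u-u_-|&\le C\epsilon\theta+C_*,\label{eq:b0}\\
  |\nabla\tilde u+\epsilon\theta_0\,r\otimes\mathbf n|+h|\nabla^2\tilde u|
  &\le C\epsilon^2\theta+C_*,\label{eq:b1}\\
  |\nabla\Theta-\theta\mathbf n|+h|\nabla^2\Theta|&\le C\epsilon\theta+C_*.\label{eq:b2}
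\end{align}
Moreover, $\theta(t,x')\le C\theta(t,x)+C_*$ for $|x'-x|\le Ch$.
\end{lemma}
\begin{proof}
One has $|\nabla X-\epsilon\mathbf n/h|\le C_*(\jap X+m^K)$ and
$|\nabla^2X|\le C_*/h$. Since $\epsilon\ge c_*$ and $hm^K\to0$, every term bounded by
$C_*m^K\jap X^{-2}$ is at most $\epsilon^2\theta$ for small $h$. Where $\chi\ne1$, one
has $|X|\ge c_*/h$ and $\theta\le C_*h$. These facts give \eqref{eq:b2} and the last
statement. They also show that it suffices to prove \eqref{eq:b0} and \eqref{eq:b1}
near $\Sigma$. There,
\[
  \tilde u=U(\pi,\psi/h-\phi)+(1-\sigma)(u^--u_-)+\sigma(u^+-u_+)+(\tilde u-\bar u_\phi).
\]
The first term is covered by \eqref{eq:profile}; its derivatives with respect to $\pi$
contribute $C_*$. Since $|u^\pm-u_\pm|\le C_*|\psi|$, the next two terms have gradients
bounded by $C_*$ and Hessians bounded by $C_*/h$. For \eqref{eq:b0}, use
$\theta|\psi|\le1+h|\phi|\theta$. The last term is $h$ times a moderate layer function.
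Its gradient and $h$ times its Hessian are bounded by $C_*m^K(\jap{\psi/h}^{-2}+h)$,
and $\jap{\psi/h}^{-2}\le C_*m^K\jap X^{-2}$.
\end{proof}

\subsection{Two Auxiliary Inequalities}

In the next definitions, all matrices are evaluated at $u_-$, and a dot denotes the
derivative with respect to $u$ in the direction $r$. Set
\[
  \ell_j=(A_j-\nu_jA_\nu)^T\ell,\qquad J_j=\ell_j\ell^T-\ell\,\ell_j^T,
  \qquad\text{so that}\quad J_j^T=-J_j,\quad\sum_j\nu_jJ_j=0 .
\]
For $Y=(Y_1,\dots,Y_d)$ with $Y_k\in\R^{d+2}$, let $Y_\nu=\sum_k\nu_kY_k$ and
\begin{align*}
  Q_1(Y)&=\sum_kY_k\cdot S(A_\nu-\lambda)^TY_k,\\
  Q_2(Y)&=2\sum_jY_\nu\cdot S\dot A_j^TY_j
  -\sum_kY_k\cdot\bigl(\dot S(A_\nu-\lambda)^T+S\dot A_\nu^T\bigr)Y_k,\\
  Q_3(Y)&=\Bigl(\sum_k(A_k-\lambda\nu_k)^TY_k\Bigr)\cdot\Bigl(\sum_jJ_jY_j\Bigr).
\end{align*}
Let $Y^\flat$ be the part of $Y$ orthogonal to $Y^\circ=(\nu_1\ell,\dots,\nu_d\ell)$.

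\begin{lemma}\label{lem:algebra}
There is a constant $c_1>0$, depending only on the scheme and $\cK$, such that
\[
  Q_1(Y)+2c_1Q_3(Y)\ge c|Y^\flat|^2,\qquad Q_2(Y)\ge c|Y|^2-C|Y^\flat|^2 .
\]
\end{lemma}
\begin{proof}
Write $Y_k=\xi_k\ell+Y_k^\perp$ with $\ell\cdot Y_k^\perp=0$, and let
$\tau=\xi-(\xi\cdot\nu)\nu$. Then $|Y^\flat|^2=|\tau|^2|\ell|^2+|Y^\perp|^2$. Since
$\lambda$ is the smallest eigenvalue and is simple, the symmetric matrix
$S(A_\nu-\lambda)^T$ is positive semidefinite with kernel $\R\ell$. Thus,
$Q_1\ge c|Y^\perp|^2$. Up to $O(|Y^\perp|)$, the two factors of $Q_3$ are
\[
  A_\tau^T\ell\qquad\text{and}\qquad|\ell|^2A_\tau^T\ell-(\ell\cdot A_\tau^T\ell)\,\ell .
\]
By Lemma~\ref{lem:coupling} and compactness, their scalar product is at least
$c|\tau|^2$. Hence $Q_3\ge c|\tau|^2-C|Y^\perp|^2$, and the first inequality holds for
small $c_1$. The second follows from Young's inequality, because \eqref{eq:Sl} and
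\eqref{eq:normalisation} give
\[
  Q_2(Y^\circ)=\ell\cdot S\dot A_\nu^T\ell=(\ell\cdot S\ell)\,\ell\cdot\dot A_\nu r
  =2b\,\ell\cdot S\ell\ge c .\qedhere
\]
\end{proof}

For a grid function $Y$, let $Y^\sharp(x)$ be the maximum of all $|D_j^+Y_k(x')|$ with
$|x'-x|_\infty\le(2M+2)h$. Then $\norm{Y^\sharp}^2\le C\sum_{j,k}\norm{D_j^+Y_k}^2$ and
$h\norm{Y^\sharp}\le C\norm Y$. Define
\[
  \cD=\sumh\epsilon\theta|Y|^2+h\norm{Y^\sharp}^2 .
\]
The next inequality is of Hardy type.

\begin{lemma}\label{lem:Hardy}
If $\epsilon_0$ and $h$ are small, then
$\cD\le C\bigl(\sumh\epsilon\theta_0|Y|^2+h\norm{Y^\sharp}^2\bigr)+C_*\norm Y^2$.
\end{lemma}
\begin{proof}
The function $\Psi(X)=-X\jap X^{-2}$ satisfies $\Psi'\ge\frac12\jap X^{-2}-C\sech^2X$.
Let $\Psi_j=\chi\epsilon\Psi(X)\nu_j$. As in Lemma~\ref{lem:background},
\[
  \sum_jD_j^-\Psi_j\ge\bigl(\tfrac12-C\epsilon\bigr)\epsilon\theta-C\epsilon\theta_0-C_*,
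  \qquad|\Psi_j|^2\le h\epsilon\theta .
\]
Summation by parts gives
\[
  \sumh|Y|^2\sum_jD_j^-\Psi_j
  =-\sum_j\sumh\Psi_j\bigl(2Y\cdot D_j^+Y+h|D_j^+Y|^2\bigr)
  \le\tfrac14\sumh\epsilon\theta|Y|^2+Ch\norm{Y^\sharp}^2 .
\]
Combining the two inequalities proves the claim.
\end{proof}

\subsection{The Energy Estimate}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
\emph{Step 1: the adjoint scheme.} Let $\partial_t\zeta-L^*\zeta=g$ and
$Y_k=D_k^+\zeta$. If $F_{j,n}(x)$ denotes $\partial F_j/\partial u_n$, evaluated on the
stencil of $\tilde u$ at $x$, then
\[
  -L^*\zeta(x)=\sum_{j,n}F_{j,n}(x-nhe_j)^TY_j(x-nhe_j).
\]
Freeze the arguments of these matrices at $\tilde u(x)$. By \eqref{eq:frozen},
\begin{equation}\label{eq:adjoint}
  \partial_t\zeta+\sum_jA_j^TD_j\zeta+h\sum_jS^{-1}H_jD_j^-Y_j
  +\sum_{j,n}B_{j,n}Y_j(\cdot-nhe_j)=g,
\end{equation}
where $A_j$, $S$ and $H_j$ are now evaluated at $\tilde u(x)$. Each $B_{j,n}$ is a
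smooth function of nearby values of $\tilde u$ and vanishes if they coincide. By
\eqref{eq:b1},
\begin{equation}\label{eq:B}
  |B_{j,n}|\le h(C\epsilon\theta+C_*),\qquad|D_k^+B_{j,n}|\le C\epsilon^2\theta+C_* .
\end{equation}

Let $\mu>0$ be a small constant, to be chosen below, and assume $\epsilon\le\mu$. The
constants $c,C$ do not depend on $\mu$, but $C_*$ may. A term is called
\emph{negligible} if its modulus is at most
\[
  C\mu\cD+C_*\bigl(\norm Y^2+h^{-1}\norm g^2\bigr).
\]
Put $\bar Y=|Y|+hY^\sharp$. Since $h\theta^2\le\epsilon\theta$, Young's inequality shows
that the grid sums of
\begin{equation}\label{eq:negligible}
  (\mu\epsilon\theta+C_*)\bar Y^2,\qquad(\mu\theta+C_*)\bar Y\,hY^\sharp,\qquad
  |g|\bigl((\theta+C_*)\bar Y+Y^\sharp\bigr)
\end{equation}
are negligible. Two further facts are used repeatedly. Firstly, the values of $Y_j$ and
$D_j\zeta$ at stencil points around $x$ differ from $Y_j(x)$ by $O(hY^\sharp)$.
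Secondly, for a matrix function $\Gamma$ and $Z\in\{Y_k,D_k\zeta\}$,
\begin{equation}\label{eq:commutator}
\begin{aligned}
  [D_j,\Gamma]Z&=\frac1h\sum_n\alpha_n\bigl(\Gamma(x+nhe_j)-\Gamma(x)\bigr)Z(x+nhe_j)\\
  &=(\partial_j\Gamma)Y_k+O\bigl(h|\nabla^2\Gamma|\,|Y|+|\nabla\Gamma|\,hY^\sharp\bigr),
\end{aligned}
\end{equation}
where the derivatives in the remainder are maximised over the stencil region.

\emph{Step 2: the weighted energy.} Let $a=1+\mu\Theta$ and
$\cE_0=\sum_k\scp{Y_k}{aSY_k}$. If $\Gamma$ is $a$ times a smooth function of
$\tilde u$, Lemma~\ref{lem:background} gives
\begin{equation}\label{eq:Gamma}
  |\nabla\Gamma|\le C\mu\theta+C_*,\qquad h|\nabla^2\Gamma|\le C\mu\epsilon\theta+C_* .
\end{equation}
Apply $D_k^+$ to \eqref{eq:adjoint} and take the scalar product with $2aSY_k$. The
terms with $B_{j,n}$ are negligible by \eqref{eq:B}. So is the term with $g$, after
summation by parts.

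In the dissipative term, use $D_k^+D_j^-Y_j=D_j^-D_j^+Y_k$ and sum by parts. It
contributes
\[
  2h\sum_{j,k}\scp{D_j^+Y_k}{aH_jD_j^+Y_k}\ge ch\norm{Y^\sharp}^2
\]
to $\cE_0'$, plus terms with a difference quotient on a coefficient. These are of the
second type in \eqref{eq:negligible}.

The convective term is
$D_k^+(A_j^TD_j\zeta)=A_j^TD_jY_k+(D_k^+A_j^T)D_j\zeta(\cdot+he_k)$. Since
$\Gamma=aSA_j^T$ is symmetric and $D_j$ is skew-adjoint,
\[
  -2\scp{Y_k}{\Gamma D_jY_k}=\scp{Y_k}{[D_j,\Gamma]Y_k}.
\]
By \eqref{eq:commutator}, \eqref{eq:Gamma} and \eqref{eq:b1}, the remaining part of
$\cE_0'$ is therefore, up to negligible terms,
\[
  \sum_k\Bigl\langle Y_k,\Bigl(\partial_t(aS)+\sum_j\partial_j(aSA_j^T)\Bigr)Y_k\Bigr\rangle
  -2\sum_{j,k}\scp{Y_k}{aS(\partial_kA_j)^TY_j}.
\]
In this expression, replace $\nabla a$ by $\mu\theta\mathbf n$ and $\nabla\tilde u$ by
$-\epsilon\theta_0\,r\otimes\mathbf n$. Then replace $\tilde u$ by $u_-$, $s$ by
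$\lambda$, and $a$ by $1$. By Lemma~\ref{lem:background}, each replacement causes an
error of the first type in \eqref{eq:negligible}. The result is
\begin{equation}\label{eq:E0}
  \cE_0'\ge ch\norm{Y^\sharp}^2+\sumh\bigl(\mu\theta Q_1(Y)+\epsilon\theta_0Q_2(Y)\bigr)
  +\text{negligible}.
\end{equation}

\emph{Step 3: the compensator.} Let $\Gamma_{kj}=\Theta(\nu_kJ_j-\nu_jJ_k)$ and
\[
  \cE_1=\sum_{j,k}\scp{D_k\zeta}{\Gamma_{kj}D_j\zeta},\qquad|\cE_1|\le C\norm Y^2 .
\]
Since $\Gamma_{kj}^T=\Gamma_{jk}$, the underlying bilinear form is symmetric. Since
$\Gamma_{kj}=-\Gamma_{jk}$ and the operators $D_j$ commute,
$\sum_{j,k}\Gamma_{kj}D_kD_j\zeta=0$. Hence,
\[
  \cE_1'=\sum_{j,k}\scp{D_k\zeta}{(\partial_t\Gamma_{kj})D_j\zeta}
  -2\sum_{j,k}\scp{\partial_t\zeta}{[D_k,\Gamma_{kj}]D_j\zeta}.
\]
By \eqref{eq:b2} and $\sum_k\nu_kJ_k=0$, the quantities
\[
  \partial_t\Gamma_{kj}+s\theta(\nu_kJ_j-\nu_jJ_k),\qquad
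  \sum_k\partial_k\Gamma_{kj}-\theta J_j,\qquad h\nabla^2\Gamma_{kj}
\]
are bounded by $C\epsilon\theta+C_*$, and $|\nabla\Gamma_{kj}|\le C\theta+C_*$. Also,
$|\partial_t\zeta|\le C\bar Y+|g|$. With \eqref{eq:commutator}, this yields
\[
  \mu\cE_1'=-2\mu\sumh\theta\,(\partial_t\zeta+sY_\nu)\cdot\sum_jJ_jY_j+\text{negligible}.
\]
In $\cT$, equations \eqref{eq:adjoint} and \eqref{eq:B} give, for small $h$,
\[
  \partial_t\zeta+sY_\nu=-\sum_k\bigl(A_k(u_-)-\lambda\nu_k\bigr)^TY_k+g
  +O\bigl((\epsilon+|\tilde u-u_-|)|Y|+hY^\sharp\bigr).
\]
Using \eqref{eq:b0} and \eqref{eq:negligible}, it follows that
\begin{equation}\label{eq:E1}
  \mu\cE_1'=2\mu\sumh\theta Q_3(Y)+\text{negligible}.
\end{equation}

\emph{Step 4: combination.} For small $\mu$, the energy $\cE=\cE_0+c_1\mu\cE_1$ is
equivalent to $\norm Y^2$. By \eqref{eq:E0}, \eqref{eq:E1} and
Lemmas~\ref{lem:algebra} and \ref{lem:Hardy},
\[
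  \cE'\ge(c-C\mu)\cD+\sumh(c\mu-C\epsilon)\theta|Y^\flat|^2
  -C_*\bigl(\norm Y^2+h^{-1}\norm g^2\bigr).
\]
Choose first $\mu$ and then $\epsilon_0$ such that the first two terms are
non-negative. This choice depends only on the scheme, $\cK$ and $s_0$. Since
$\norm{\partial_t\zeta}\le C\norm Y+\norm g$, Gronwall's inequality can be applied
backwards in time to $\cE+\norm\zeta^2$. It gives
\begin{equation}\label{eq:H1}
  \max_{[0,t]}\norm\zeta_1^2\le C_*\Bigl(\norm{\zeta(t)}_1^2+h^{-1}\int_0^t\norm g^2\Bigr).
\end{equation}

\emph{Step 5: duality.} The two equations imply
\[
  \scp{\omega(t)}{\zeta(t)}-\int_0^t\scp\omega g
  =\scp{\omega(0)}{\zeta(0)}+\int_0^t\scp{g_0}\zeta .
\]
Assume $\omega\not\equiv0$. Choose $\zeta(t)$ with $\norm{\zeta(t)}_1=1$ and
$\scp{\omega(t)}{\zeta(t)}=\norm{\omega(t)}_{-1}$, and take
$g=-h\omega\,(h\int_0^t\norm\omega^2)^{-1/2}$. Then the left-hand side is the quantity
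to be estimated, and \eqref{eq:H1} shows that $\norm\zeta_1\le C_*$ on $[0,t]$.
\end{proof}

\section{Convergence}
\label{sec:convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u_h^0$ consist of the grid values of $\tilde u(0)$. With a view to
Corollary~\ref{cor:RK}, a defect is admitted:
\begin{equation}\label{eq:defect}
  \partial_tu_h+\cF(u_h)=g_h,\qquad\int\norm{g_h}_{-1}\,dt=o(h^{1+d/2}).
\end{equation}
On the grid, $\partial_t\tilde u+\cF(\tilde u)=R(\tilde u)+\partial_t\Lambda$ with
$\Lambda=hH_0\Delta_h\int_0^t(P_m-\bar P_m)w(\tilde u)\,dt'$. By
Theorem~\ref{thm:approximate} and Lemma~\ref{lem:aliasing},
\[
  \norm{R(\tilde u)}_\infty+\norm\Lambda_\infty\le C_*m^Kh^3\le C_*h^{11/4}=o(h^{1+d/2}).
\]
The function $\omega=u_h-\tilde u+\Lambda$ solves $\partial_t\omega+L\omega=g_0$, where
\[
  g_0=g_h-R(\tilde u)-\bigl(\cF(u_h)-\cF(\tilde u)-L\omega\bigr).
\]
As long as $\norm\omega_\infty$ stays below a small constant, all states lie in a fixed
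compact subset of $\cU$. Taylor's formula, \eqref{eq:inverse} and
$\norm{\Delta_hP_ma}_{-1}\le Cm\norm a$ then give
\[
  \norm{\cF(u_h)-\cF(\tilde u)-L\omega}_{-1}
  \le C\bigl(\norm\Lambda+h^{-d/2}\norm\omega^2+hm\norm\omega\bigr).
\]
Set $Z(t)=\max_{[0,t]}\norm\omega_{-1}+(h\int_0^t\norm\omega^2)^{1/2}$. By
Theorem~\ref{thm:stability} and \eqref{eq:data},
\[
  Z\le o(h^{1+d/2})+C_*h^{-1-d/2}Z^2+C_*mh^{1/2}Z .
\]
Since $mh^{1/2}\to0$ and $Z$ is continuous, $Z=o(h^{1+d/2})$ on the interval
considered. By \eqref{eq:inverse},
\begin{equation}\label{eq:final}
  \norm\omega=o(h^{d/2})=o(h),\qquad\norm\omega_\infty=o(1).
\end{equation}
Thus, the assumed bound on $\norm\omega_\infty$ is never reached. The solution extends
to $[0,T]$, and \eqref{eq:final} holds uniformly. This proves (i).

By \eqref{eq:leading} and Theorem~\ref{thm:approximate}, $\tilde u$ differs from
$u+\chi\,(U(\pi,\psi/h-\phi)-u_\pm)$ by at most $C_*m^Kh$. This proves (iii). Each strip
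$nh\le\psi<(n+1)h$ contains at most $C_*h^{1-d}$ grid points, and $U-u_\pm$ decreases
rapidly. Together with \eqref{eq:final}, this gives the upper bound in (ii). Finally,
the strip $|\psi/h-\phi|\le d$ contains at least $c_*h^{1-d}$ grid points. By
\eqref{eq:profile}, the profile has distance at least $c\epsilon$ from both $u_-$ and
$u_+$ there. Hence, (iii) gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planar}]
Choose the extensions $u^\pm$ constant near $\{0\}\times\Sigma_0$. Near this set,
$u_1=\bar u_0$ is an exact travelling wave, so $R(u_1)=0$. Use the last statement of
Theorem~\ref{thm:Majda} in the proof of Theorem~\ref{thm:approximate}. By induction,
all $q$, $\phi_k$ and $V$ vanish near $\{0\}\times\Sigma_0$, and $q(0)=0$. Hence,
$\tilde u(0)=\bar u_0(0)$, which is the stated function.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:RK}]
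In the maximum norm, $h^2\Delta_hP_m$ is bounded by $Ch^2m^{d+2}\le C$. Thus, all
derivatives of $h\cF$ are bounded in this norm, uniformly in $h$, for states in a
compact subset of $\cU$. The local error of a Runge--Kutta step is therefore
$O((\Delta t/h)^{N+1})$. Between two time levels, define $u_h$ as the exact solution of
\eqref{eq:scheme2} starting from the last iterate, plus the linear interpolant in time
of zero and the local error. This function is continuous, and its defect satisfies
$\norm{g_h}_\infty\le Ch^{-1}(\Delta t/h)^N=o(h^{1+d/2})$. Hence, \eqref{eq:defect}
holds as long as the iterates stay in the compact set, and the previous proof applies.
\end{proof}

\section{Summary and Conclusions}
\label{sec:summary}

Entropy stable flux differencing schemes have been shown to converge to weak, moving,
curved shock fronts of the Euler equations in two and three space dimensions. The
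formal order can be arbitrarily high. For such flows and prepared initial data, this
answers the convergence question raised in \cite{ranocha2018}. The schemes select the
classical shock front, although the entropy inequality does not in general determine a
unique solution.

The entropy enters the proof through the symmetriser $S$ and through the form of the
dissipation. Of the volume fluxes, only smoothness, symmetry and consistency have been
used. Thus, all smooth entropy conservative fluxes converge at the same rate, in line
with the observation in \cite{ranocha2018} that none of them is clearly more accurate
than the others.

Several questions remain open. Firstly, point values or cell averages of discontinuous
initial data do not satisfy \eqref{eq:data}. They create an initial layer and outgoing
waves, which have not been analysed here. Secondly, the energy estimate requires weak
shocks, and nothing is proven about strong shocks or intersecting fronts. Thirdly,
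Lemma~\ref{lem:symbol} fails for a shock at rest and aligned with the grid. Similar
resonances occur for fully discrete schemes at a fixed CFL number \cite{liuyu1999},
which Corollary~\ref{cor:RK} approaches only as $N\to\infty$. Finally, it would be of
interest to extend the adjoint estimate to discontinuous Galerkin operators and to
dissipation controlled by shock sensors.

\begin{thebibliography}{99}\small
\bibitem{benzoni2002} S. Benzoni-Gavage, P. Huot. Existence of semi-discrete shocks.
\emph{Discrete Contin. Dyn. Syst.} 8 (2002).
\bibitem{benzoniserre2007} S. Benzoni-Gavage, D. Serre. \emph{Multidimensional
Hyperbolic Partial Differential Equations}. Oxford University Press, 2007.
\bibitem{bianchini2003} S. Bianchini. BV solutions of the semidiscrete upwind scheme.
\emph{Arch. Ration. Mech. Anal.} 167 (2003).
\bibitem{ccvw2026} G. Chen, J. Cheng, A. F. Vasseur, Y. Wang. Uniqueness and stability
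of planar shock wave to 2D compressible Euler equations in the vanishing viscosity
limit of compressible Navier--Stokes equations. arXiv:2610.10341 (2026).
\bibitem{chen2026} X.-K. Chen, Y. Liu, C.-W. Shu. The error estimate of entropy-stable
discontinuous Galerkin methods for hyperbolic conservation laws. arXiv:2608.06642
(2026).
\bibitem{chiodaroli2015} E. Chiodaroli, C. De Lellis, O. Kreml. Global ill-posedness of
the isentropic system of gas dynamics. \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{coeuret2023} L. Coeuret. Linear stability of discrete shock profiles for
systems of conservation laws. arXiv:2311.02507 (2023).
\bibitem{diperna1983} R. J. DiPerna. Convergence of approximate solutions to
conservation laws. \emph{Arch. Ration. Mech. Anal.} 82 (1983).
\bibitem{feireisl2020} E. Feireisl, M. Luk\'a\v cov\'a-Medvid'ov\'a, H. Mizerov\'a.
Convergence of finite volume schemes for the Euler equations via dissipative
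measure-valued solutions. \emph{Found. Comput. Math.} 20 (2020).
\bibitem{fisher2013} T. C. Fisher, M. H. Carpenter. High-order entropy stable finite
difference schemes for nonlinear conservation laws: Finite domains. \emph{J. Comput.
Phys.} 252 (2013).
\bibitem{fjordholm2017} U. S. Fjordholm, R. K\"appeli, S. Mishra, E. Tadmor.
Construction of approximate entropy measure-valued solutions for hyperbolic systems of
conservation laws. \emph{Found. Comput. Math.} 17 (2017).
\bibitem{freistuhler2010} H. Freist\"uhler, P. Szmolyan. Spectral stability of
small-amplitude viscous shock waves in several space dimensions. \emph{Arch. Ration.
Mech. Anal.} 195 (2010).
\bibitem{friesecke1999} G. Friesecke, R. L. Pego. Solitary waves on FPU lattices I.
\emph{Nonlinearity} 12 (1999).
\bibitem{goodman1986} J. Goodman. Nonlinear asymptotic stability of viscous shock
profiles for conservation laws. \emph{Arch. Ration. Mech. Anal.} 95 (1986).
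\bibitem{goodmanxin1992} J. Goodman, Z. Xin. Viscous limits for piecewise smooth
solutions to systems of conservation laws. \emph{Arch. Ration. Mech. Anal.} 121 (1992).
\bibitem{gmwz2005} O. Gu\`es, G. M\'etivier, M. Williams, K. Zumbrun. Existence and
stability of multidimensional shock fronts in the vanishing viscosity limit.
\emph{Arch. Ration. Mech. Anal.} 175 (2005).
\bibitem{gmwz2006} O. Gu\`es, G. M\'etivier, M. Williams, K. Zumbrun. Navier--Stokes
regularization of multidimensional Euler shocks. \emph{Ann. Sci. \'Ecole Norm. Sup.} 39
(2006).
\bibitem{klingenberg2020} C. Klingenberg, O. Kreml, V. M\'acha, S. Markfelder. Shocks
make the Riemann problem for the full Euler system in multiple space dimensions
ill-posed. \emph{Nonlinearity} 33 (2020).
\bibitem{lefloch2002} P. G. LeFloch, J.-M. Mercier, C. Rohde. Fully discrete, entropy
conservative schemes of arbitrary order. \emph{SIAM J. Numer. Anal.} 40 (2002).
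\bibitem{liuyu1999} T.-P. Liu, S.-H. Yu. Continuum shock profiles for discrete
conservation laws I, II. \emph{Comm. Pure Appl. Math.} 52 (1999).
\bibitem{lukacova2023} M. Luk\'a\v cov\'a-Medvid'ov\'a, P. \"Offner. Convergence of
discontinuous Galerkin schemes for the Euler equations via dissipative weak solutions.
\emph{Appl. Math. Comput.} 436 (2023).
\bibitem{majda1983a} A. Majda. The stability of multi-dimensional shock fronts.
\emph{Mem. Amer. Math. Soc.} 275 (1983).
\bibitem{majda1983b} A. Majda. The existence of multi-dimensional shock fronts.
\emph{Mem. Amer. Math. Soc.} 281 (1983).
\bibitem{metivier2001} G. M\'etivier. Stability of multidimensional shocks. In
\emph{Advances in the Theory of Shock Waves}, Birkh\"auser, 2001, 25--103.
\bibitem{ranocha2018} H. Ranocha. Comparison of some entropy conservative numerical
fluxes for the Euler equations. \emph{J. Sci. Comput.} 76 (2018), 216--242. Numbering as
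in arXiv:1701.02264.
\bibitem{ranocha2026} H. Ranocha. Convergence of entropy-conservative
summation-by-parts discretizations to smooth solutions of hyperbolic conservation laws.
arXiv:2607.27049 (2026).
\bibitem{majdaralston1979} A. Majda, J. Ralston. Discrete shock profiles for systems of
conservation laws. \emph{Comm. Pure Appl. Math.} 32 (1979).
\bibitem{shizuta1985} Y. Shizuta, S. Kawashima. Systems of equations of
hyperbolic-parabolic type with applications to the discrete Boltzmann equation.
\emph{Hokkaido Math. J.} 14 (1985).
\bibitem{strang1964} G. Strang. Accurate partial difference methods II. Non-linear
problems. \emph{Numer. Math.} 6 (1964).
\bibitem{tadmor1987} E. Tadmor. The numerical viscosity of entropy stable schemes for
systems of conservation laws I. \emph{Math. Comp.} 49 (1987).
\bibitem{tadmor1989} E. Tadmor. Convergence of spectral methods for nonlinear
conservation laws. \emph{SIAM J. Numer. Anal.} 26 (1989).
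\bibitem{tadmor1991} E. Tadmor. Local error estimates for discontinuous solutions of
nonlinear hyperbolic equations. \emph{SIAM J. Numer. Anal.} 28 (1991).
\bibitem{wei2026} Y. Wei, C.-W. Shu. A class of high-order discontinuous-Galerkin
methods satisfying infinitely many entropy conditions with provable error estimates and
strong convergence for general nonlinear conservation laws. arXiv:2609.04687 (2026).
\bibitem{worku2026} Z. A. Worku, D. C. Del Rey Fern\'andez, D. W. Zingg. Convergence of
entropy-stable continuous summation-by-parts discretizations of symmetric hyperbolic
conservation laws. arXiv:2603.18369 (2026).
\end{thebibliography}

\end{document}
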